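\documentclass[a4paper,11pt]{article}
\usepackage{hyperref,amssymb,amsmath,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{assu}{Assumption}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\hE}{\hat{\mathbf{E}}}
\newcommand{\hP}{\hat{\mathbf{P}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{Spectral dimension of critical long-range percolation on $\mathbb{Z}^d$\\ below the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Alexander--Orbach conjecture is shown to fail for critical percolation on $\Zd$, $1\leq d\leq 5$, with edge probabilities decaying like $\|x-y\|^{-d-\alpha}$, when $\eps=3\alpha-d$ is small and positive. The upper and lower spectral dimensions of the incipient infinite cluster are almost surely $\frac43-\frac{\eps}{18d}+o(\eps)$. At the upper critical dimension, $\eps=0$, the return probability of the random walk is $t^{-2/3}(\log t)^{1/36+o(1)}$.
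\end{abstract}

\section{Introduction}

Alexander and Orbach \cite{AO} conjectured that the return probability $p_{2t}(0,0)$ of the simple random walk on a large critical percolation cluster decays like $t^{-d_s/2}$ with $d_s=4/3$, whatever the dimension. In mean-field settings this is now well understood. It was proved for trees in \cite{BK}, for high-dimensional lattices by Kozma and Nachmias \cite{KN}, and for high-dimensional long-range models in \cite{HHH}. For the critical Erd\H{o}s--R\'enyi graph, Croydon \cite{Cr} showed that the walk converges to a diffusion on a continuum random tree with finitely many pairs of points fused, whose spectral dimension is again $4/3$. The lattice scaling limit anticipated there has recently been obtained in high dimensions \cite{BH,CCF}.

Below the upper critical dimension the conjecture is believed to be false, on the evidence of simulations and of a non-rigorous expansion in dimension $6-\eps$ \cite{HKL}. Rigorous results exist for diamond-type recursive graphs \cite{HK,Ne}, and the scaling limit of the walk on the triangular lattice has been constructed \cite{DMMY}. However, we know of no proof that $d_s\neq4/3$ for a translation-invariant Bernoulli percolation model on $\Zd$. The aim of this article is to give one, and to compute the first-order deviation from $4/3$.

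We consider long-range percolation, in which distinct $x,y\in\Zd$ are joined independently with probability $1-\exp(-\beta\|x-y\|^{-d-\alpha})$, for an arbitrary norm $\|\cdot\|$. For $\alpha<2$ the upper critical dimension is $3\alpha$, so we fix $1\leq d\leq5$ and put $\eps:=3\alpha-d$. Let $K$ be the cluster of the origin at the critical point $\beta_c$. By an incipient infinite cluster (IIC) we mean any subsequential local limit, as $n\to\infty$, of the rooted graph $K$ conditioned on $|K|\geq n$. We will show that, almost surely on any IIC, both the limit inferior and the limit superior of $-2\log p_{2t}(0,0)/\log t$ are constants of the form
\begin{equation}\label{main}
\frac43-\frac{\eps}{18d}+o(\eps),\qquad \eps\downarrow0.
\end{equation}
In particular, the conjecture fails for every sufficiently small $\eps>0$. At $\eps=0$ it fails in its up-to-constants form, since in probability
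\begin{equation}\label{mainlog}
p_{2t}(0,0)=t^{-2/3}(\log t)^{1/36+o(1)}.
\end{equation}
Both statements follow from a two-sided estimate for $p_{2t}(0,0)$ that is sharp up to tight random factors; see Theorems \ref{heat} and \ref{spec}. No spread-out assumption is needed. We do not prove that the two limits in (\ref{main}) coincide for fixed $\eps>0$, and nearest-neighbour percolation in dimensions two to five is not covered.

The mechanism can be seen from the picture in \cite{Cr}. Fusing finitely many pairs of points in a tree does not change its spectral dimension. For $\eps>0$, a cluster still looks like a tree on any given scale, but it acquires a macroscopic cycle with probability of order $\eps$ on each scale. These cycles accumulate. On scale $r$, the volume is of order $r^{2\alpha-\eps/2}$ and the resistance is $r^{\alpha-5\eps/24+o(\eps)}$. The resistance thus exceeds the square root of the volume by a power, which is what makes $d_s<4/3$.

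Our framework is Hutchcroft's renormalisation method \cite{H1,H2,H3}, in which the edges are added in order of scale and the moments of the cluster are followed by differential equations. From that work we take the cut-off model, the use of the Harris inequality to control the interaction of two clusters, and one theorem at $\eps=0$ (Theorem \ref{hut} below). The second-order flow of the volume at $\eps=0$ was computed in \cite{H3}, and the volume exponent for $\eps>0$ is known from \cite{H2}. We derive the volume estimates again, as we need them uniformly in $\eps$. The critical point is located by a shooting argument in the manner of Bleher and Sinai \cite{BS}. In the physics literature, the expansion in $3\alpha-d$ appears in \cite{JOWH}, and the idea of treating a loop diagram as an electrical network in \cite{SJO}. Deducing heat kernel bounds from volume and resistance follows \cite{BCK,KM}. The main new steps are a comparison between the repulsion of two clusters and the probability that they are joined by a bridge, which gives the loop correction to the resistance, and tail bounds for the resistance that hold uniformly over scales.

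Section \ref{sec2} derives the differential equations, and Section \ref{sec3} gives first estimates when the interaction is weak. In Section \ref{sec4} we identify the tree limit and the loop corrections. Section \ref{sec5} shows that the critical model has weak interaction on all large scales. Resistances are estimated in Section \ref{sec6}, and the results on the random walk are stated and proved in Section \ref{sec7}. Two technical lemmas are deferred to an appendix.

\section{Cut-off clusters and their interaction}\label{sec2}

Rescaling the norm only changes $\beta$, so we suppose that the unit ball $\mathbb{B}$ has volume one. Let each pair $\{x,y\}$ carry an independent Poisson process on $(0,\infty)$ of intensity $\Phi_r(x-y)\,dr$, where
\[\Phi_r(x):=a_r\one_{\{0<\|x\|\leq r\}},\qquad a_r:=\beta r^{-d-\alpha-1},\qquad \varphi_r:=\sum_x\Phi_r(x)=a_rr^d(1+O(1/r)).\]
Let $\omega_r$ be the graph formed by the pairs with an arrival by scale $r$, and write $\Pp_r,\E_r$ for its law and expectation. Up to a constant factor in $\beta$, $\omega_\infty$ is the model of the introduction. The subscript $r$ is often omitted, and a prime denotes $d/dr$. Let $K(x)$ be the cluster of $x$, $K:=K(0)$, and
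\[G(x):=\Pp(0\lra x),\qquad m_k:=\E|K|^k,\qquad \chi:=m_1,\qquad S:=m_2/\chi.\]
The size-biased law of a cluster with a marked point is defined by $\hE f(K,x):=\chi^{-1}\E\sum_{x\in K}f(K,x)$. Thus $S=\hE|K|$.

If $R$ is the effective resistance with unit conductances, we put $\ell:=1+R$. With this convention, when an edge $\{y,z\}$ joins two clusters, the series law reads $\ell(x,x')=\ell(x,y)+\ell(z,x')$. We abbreviate $\ell(0,x)$ to $\ell$ under $\hE$, and set
\[\rho:=\hE\ell,\qquad W:=\chi\rho.\]

We use the Harris and BK inequalities freely, together with the following standard facts \cite{AB,DT,Gr}. First, $\chi_\infty<\infty$ if and only if $\beta<\beta_c$. Second, the set of $(\alpha,\beta,r)$ with $r<\infty$ and $\chi_r<\infty$ is open, and $\chi_r$ diverges at its boundary. On this set $|K|$ has locally uniform exponential tails, so the expectations considered below are continuous in the parameters and absolutely continuous in $r$, with derivatives given by Russo's formula. Unless stated otherwise, $c$, $C$ and the constants implicit in $\lesssim$ depend only on $d$ and the norm; $(\alpha,\beta)$ will always be close to $(d/3,\beta_c(d/3))$.

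A \emph{connection function} of points $x_1,\dots,x_k$ is an increasing function $F$ of the graph, with values in $[0,1]$, that vanishes unless the points lie in one cluster and is determined by that cluster. For $A\subset\Zd$, let $F^A$ be its value once the vertices of $A$ are deleted, and put $\Delta_F(A):=\E F-\E F^A$. This is non-negative and increasing in $A$. For any function $H\geq0$ of the graph $K$, conditioning on $K$ gives
\begin{equation}\label{markov}
\E[HF;x_1\notin K]=\E H\,\E F-\E[H\Delta_F(K)]\leq\E H\,\E F.
\end{equation}
Note that $H$ need not be monotone.

\begin{lem}\label{delta}
If $H$ is increasing, then $\E[H\Delta_F(K)]\leq\E[HF;x_1\in K]$. If a connection function is given for each $(x_1,\dots,x_k)\in(\Zd)^k$, and $\Delta$ is the sum of the corresponding $\Delta_F$, then for integers $j\geq0$ and $p\geq1$,
\[\E\left[|K|^j\Delta(K)^p\right]\leq m_{kp+j}.\]
\end{lem}
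\begin{proof}
The first claim follows from (\ref{markov}) and the Harris inequality. Take $H=|K|^j\Delta(K)^{p-1}$ and sum over the points to obtain $\E[|K|^j\Delta^p]\leq\E[|K|^{j+k}\Delta^{p-1}]$. As $\Delta(A)\leq|A|m_k$, these quantities are finite, and H\"older's inequality gives the second claim.
\end{proof}

A \emph{family} $I$ consists of at least two labelled points $(x_i)_{i\in I}$ and symmetric weights $\lambda_{ij}\geq0$. Its connection function $F_I$ is $\exp(-\sum_{i<j}\lambda_{ij}\ell(x_i,x_j))$ when the points lie in one cluster. For two families, define
\begin{align*}
T_I&:=\E F_I,\qquad Q_{I,J}:=\E[F_IF_J;\text{ the two families lie in different clusters}],\\
D_{I,J}&:=T_IT_J-Q_{I,J},\\
B_{I,J}&:=\E[F_IF_J;\text{ they lie in one cluster, and some bridge separates $I$ from $J$}].
\end{align*}
Write $N$ for the total number of points, and $\|\cdot\|_1$ for the sum of absolute values over all points but the first. By Lemma \ref{delta}, $\|T_I\|_1$ and $\|D_{I,J}\|_1$ are at most $m_{N-1}$.

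Sums over $L\subset I$ will run over non-empty proper subsets, with $L^c:=I\setminus L$. The family $Ly$ consists of $(x_i)_{i\in L}$ and a new point $y$, with weight $\sum_{j\in L^c}\lambda_{ij}$ between $x_i$ and $y$. In $Iy$, the new weights are zero. If an edge $\{y,z\}$ joins a cluster containing the points of $L$ to one containing those of $L^c$, then $F_I$ jumps from $0$ to $F_{Ly}F_{L^cz}$. Finally, set $\langle X\rangle:=\sum_{y,z}\Phi(y-z)X(y,z)$ and
\[\mathcal{L}X_{I,J}:=\sum_{L\subset I}\langle X_{Ly,J}T_{L^cz}\rangle+\sum_{L\subset J}\langle X_{I,Ly}T_{L^cz}\rangle.\]

\begin{lem}\label{odes}
We have $0\leq B_{I,J}\leq D_{I,J}$, and
\begin{align}
T_I'&=\tfrac12\sum_{L\subset I}\langle T_{Ly}T_{L^cz}\rangle+\mathrm{err},\label{Teq}\\
B_{I,J}'&=\mathcal{L}B_{I,J}+\langle T_{Iy}T_{Jz}\rangle+\mathrm{err},\label{Beq}\\
D_{I,J}'&\leq\mathcal{L}D_{I,J}+\langle T_{Iy}T_{Jz}\rangle+\mathrm{err},\label{Deq}
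\end{align}
where in each case $\|\mathrm{err}\|_1\leq C_Na_rm_{N+1}$, uniformly in the weights.
\end{lem}
\begin{proof}
On the disjoint events defining $Q_{I,J}$ and $B_{I,J}$, the values of $F_I$ and $F_J$ are attained using disjoint sets of open edges. The BK inequality, applied to their level sets, gives $Q_{I,J}+B_{I,J}\leq T_IT_J$.

By Russo's formula, $T_I'=\frac12\sum_L\langle Q_{Ly,L^cz}\rangle+\E\Upsilon_I$, where $\Upsilon_I$ is the rate of increase of $F_I$ due to edges with both ends in the cluster. This is a non-negative function of the cluster, bounded by $a_r$ times its squared size. Since $\Phi\leq a_r$ and $\|D_{Ly,L^cz}\|_1\leq m_{N+1}$, we obtain (\ref{Teq}).

The event defining $B_{I,J}$ can be created by a merger in two ways. The new edge can join a cluster containing $I$ to one containing $J$, which contributes $\langle Q_{Iy,Jz}\rangle$. Alternatively, it can join a cluster containing $L^c\subset I$ to one in which a bridge separates $Ly$ from $J$, or do the same with the roles of $I$ and $J$ exchanged. (If it splits both families, then no bridge separates them.) By (\ref{markov}) and Lemma \ref{delta}, these expectations factorise up to an admissible error. Edges inside a cluster also contribute an admissible error. This proves (\ref{Beq}).

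For (\ref{Deq}), consider three families, labelled $1,2,3$, and let $Q_{123}$ be the expectation of $F_1F_2F_3$ on the event that they lie in three different clusters. We claim that
\begin{equation}\label{triple}
Q_{12}T_3-Q_{123}\leq D_{13}T_2+T_1D_{23}.
\end{equation}
Condition on the cluster $A$ of the third family. The left-hand side becomes $\E[F_3(Q_{12}-Q^A_{12})]$, where $Q_{12}^A$ is computed with $A$ deleted. Let $\mathcal{D}$ be the event that the first two families lie in different clusters before the deletion. For fixed $A$ we have $Q^A_{12}\geq\E[F_1^AF_2^A;\mathcal{D}]$, so
\[Q_{12}-Q_{12}^A\leq\E[(F_1-F_1^A)F_2;\mathcal{D}]+\E[F_1(F_2-F_2^A);\mathcal{D}]\leq\Delta_{F_1}(A)T_2+T_1\Delta_{F_2}(A).\]
Here we applied (\ref{markov}) with $H=F_i-F_i^A$. This proves (\ref{triple}).

Now differentiate $D_{I,J}=T_IT_J-Q_{I,J}$. Edges completing the connection of $I$ contribute $\frac12\sum_L\langle Q_{Ly,L^cz}T_J-Q_{Ly,L^cz,J}\rangle$. By (\ref{triple}), this is at most the first sum in $\mathcal{L}D_{I,J}$. Edges inside the cluster of $I$ contribute $\E[\Upsilon_I\Delta_{F_J}(K(x_1))]$, which is an admissible error by Lemma \ref{delta}. The same applies to $J$. Edges joining the two clusters contribute $\langle Q_{Iy,Jz}\rangle\leq\langle T_{Iy}T_{Jz}\rangle$.
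\end{proof}

We record some special cases. From Russo's formula and (\ref{markov}),
\begin{equation}\label{upper}
G'\leq G*\Phi*G,\qquad m_k'\leq\frac\varphi2\sum_{j=1}^k\binom{k+1}{j}m_jm_{k+1-j}.
\end{equation}
Let $\Delta^z:=\sum_x\Delta_{\one\{z\lra x\}}$ and $\Delta^\Phi:=\sum_z\Phi(z)\Delta^z(K)$. Moving the origin to an end of the new edge, we obtain the exact equations
\begin{equation}\label{exact}
\chi'=\varphi\chi^2-\chi\hE\Delta^\Phi,\quad m_2'=3\varphi\chi m_2-3\chi\hE[|K|\Delta^\Phi],\quad W'=2\varphi\chi W-2\chi\hE[\ell\Delta^\Phi]-\Theta.
\end{equation}
Here $\Theta:=\frac12\E\sum_{x,y,z\in K}\Phi(y-z)\vartheta$, and $\vartheta\in[0,\ell(0,x)]$ is the decrease of $\ell(0,x)$ on opening $\{y,z\}$. The rank-one update formula for the Laplacian gives
\begin{equation}\label{rankone}
\vartheta=\frac{\left(\ell(0,z)+\ell(x,y)-\ell(0,y)-\ell(x,z)\right)^2}{4\ell(y,z)},
\end{equation}
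unless the edge is already open. In that case $\vartheta=0$ and the right-hand side is at most $1$.

\section{Estimates at weak coupling}\label{sec3}

A natural time variable is $\tau_r:=\int_0^r\varphi_t\chi_t\,dt$, and a dot will denote $d/d\tau$. Define
\[u:=\frac{\beta\chi}{\alpha r^\alpha},\qquad V:=\frac{m_2}{\chi^3},\qquad g:=\Big(\frac\alpha\beta\Big)^3V^2r^\eps=\frac{S^2}{u^3\chi r^d},\qquad \kappa_k:=\frac{m_k}{\chi S^{k-1}},\qquad \xi:=\frac{\hE\|x\|_2^2}{r^2}.\]
The coupling $g$ measures the probability of a cycle on scale $r$. For a small parameter $\gamma>0$, we study scales on which
\begin{equation}\label{region}
|u-1|\leq\sqrt\gamma,\qquad g\leq\gamma,\qquad\kappa_4\leq36.
\end{equation}

\begin{lem}\label{apriori}
Suppose $\gamma$ is small, $0\leq\eps\leq\gamma$, $r_1\geq1/\gamma$, and (\ref{region}) holds on $[r_1,r_2]$. Then on this interval
\begin{equation}\label{rates}
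1-Cg\leq\frac{\dot\chi}{\chi}\leq1,\qquad 3-Cg\leq\frac{\dot m_2}{m_2}\leq3,\qquad\frac{d\tau}{d\log r}=\alpha u(1+O(1/r)),
\end{equation}
and $\dot\kappa_4<0$ whenever $\kappa_4\geq35$. Moreover, on $[\Lambda r_1,r_2]$, we have $\xi\leq C$, $\kappa_k\leq C$ for $k\leq300$, and
\begin{equation}\label{rhorate}
1-Cg\rho^{-1}(\hE\ell^{4/3})^{3/4}\leq\dot\rho/\rho\leq1+Cg.
\end{equation}
Here $\Lambda$ depends only on upper bounds for $\xi$ and these $\kappa_k$ at $r_1$.
\end{lem}
\begin{proof}
By Cauchy--Schwarz, $\kappa_3\leq\sqrt{\kappa_4}\leq6$. Also $a_rS^2/(\varphi\chi)\asymp g$. Lemma \ref{delta} bounds the subtracted terms in the first two equations of (\ref{exact}) by $a_rm_3$ and $3a_rm_4$, and (\ref{rates}) follows. Hence $\chi S^{k-1}$ has logarithmic derivative $2k-1+O_k(\gamma)$ in $\tau$. By (\ref{upper}),
\[\frac{\dot\kappa_4}{\kappa_4}\leq-2+\frac{10}{\sqrt{\kappa_4}}+C\gamma,\qquad\dot\kappa_k\leq(2-k+C_k\gamma)\kappa_k+C_k\sum_{j=2}^{k-1}\kappa_j\kappa_{k+1-j}.\]
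These give the claims about $\kappa_k$, by induction on $k$. Next, multiply the first inequality of (\ref{upper}) by $\|x\|_2^2$ and sum. The cross terms vanish by symmetry, so $\dot\xi\leq(1-2/\alpha+C\sqrt\gamma)\xi+C$. The coefficient is negative because $d/3\leq5/3$. Finally, by H\"older's inequality and Lemma \ref{delta}, both $\hE[\ell\Delta^\Phi]$ and $\Theta/\chi\leq a_r\hE[\ell|K|^2]$ are at most $Ca_rS^2(\hE\ell^{4/3})^{3/4}$. This yields (\ref{rhorate}).
\end{proof}

Let $\cG$ be an independent random set containing each vertex with probability $1-e^{-h}$, and put $M_h:=\Pp_\infty(0\lra\cG)$. Write $\Psi_r:=\int_r^\infty\Phi_t\,dt$.

\begin{lem}\label{ghost}
If, in the setting of Lemma \ref{apriori}, (\ref{region}) holds for all $r\geq r_1$, then $\beta=\beta_c$. Moreover, for $r\geq r_1$,
\[\chi_r/S_r\lesssim\Pp_\infty(|K|\geq S_r/2)\lesssim M_{1/S_r}\lesssim\chi_r/S_r.\]
\end{lem}
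\begin{proof}
As $\hE|K|^2\leq6S^2$, we have $\hP(S/2\leq|K|\leq CS)\geq c$. This gives the first inequality, and the second is immediate. For the third, take $h=1/S$ and condition on the cluster $K$ in $\omega_r$. If $0\lra\cG$, then either $K$ meets $\cG$, or a later edge joins $K$ to a vertex connected to $\cG$ off $K$. By Jensen's inequality, with $b:=h+\|\Psi_r\|_1M_h\geq1/S$,
\[M_h\leq\E_r\big[1-e^{-b|K|}\big]=b\chi\,\hE\Big[\frac{1-e^{-b|K|}}{b|K|}\Big]\leq(1-c)b\chi.\]
Since $\chi\|\Psi_r\|_1\leq1+2\sqrt\gamma$, this rearranges to $M_h\lesssim h\chi$. By (\ref{rates}), $\chi_r/S_r\to0$, so there is no infinite cluster and $\beta\leq\beta_c$. As $\chi_r\to\infty$, we also have $\beta\geq\beta_c$.
\end{proof}

\section{Tree limit and loop corrections}\label{sec4}

In this section we work along a sequence of parameters $(\alpha_n,\beta_n,r_n)$, not necessarily critical, with $\alpha_n\geq d/3$. In limiting expressions, $\alpha$ stands for $d/3$.

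\begin{assu}\label{as1}
We have $\alpha_n\to d/3$ and $r_n\to\infty$. There is a constant $C_0$ such that, for each $\delta\in(0,1)$ and uniformly on $[\delta r_n,r_n]$, $u\to1$, $g\to0$, and eventually $\xi\leq C_0$ and $\kappa_k\leq C_0$ for $k\leq300$.
\end{assu}

\begin{assu}\label{as2}
In addition, $\rho_{r_n}\to\infty$, and eventually $\hE\ell^{4/3}\leq C_0\rho^{4/3}$ on each of these intervals.
\end{assu}

Unless a scale is indicated, quantities are evaluated at $r=r_n$. The estimates (\ref{rates}) and (\ref{rhorate}) apply with constants depending on $C_0$, so that
\begin{equation}\label{ratios}
\chi_{tr}/\chi\to t^\alpha,\qquad S_{tr}/S\to t^{2\alpha},\qquad\text{and under Assumption \ref{as2},}\quad\rho_{tr}/\rho\to t^\alpha,
\end{equation}
locally uniformly in $t\in(0,1]$. Define
\[\psi_t(k):=\int_0^t\alpha s^{-\alpha-1}\int_{\mathbb{B}}(1-\cos(sk\cdot x))\,dx\,ds,\]
and let $X$ be the L\'evy process with exponent $\psi_1$. Its L\'evy measure is infinite and absolutely continuous, so $X_s$ has a density for $s>0$ \cite[Theorem 27.7]{Sato}.

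Given vectors $k_i\in\mathbb{R}^d$ with sum zero, and weights $\lambda$, let
\[\tilde T_I(t):=\frac1{\chi S^{N-2}}\sum_{x:\,x_1=0}\exp\Big(\mathrm{i}\sum_ik_i\cdot x_i/r\Big)T_I,\]
where $T_I$ is evaluated at scale $tr$ with weights $\lambda/\rho$. Define $\tilde B_{I,J}$ and $\tilde D_{I,J}$ in the same way. A \emph{shape} is a tree whose leaves are the labels and whose other vertices have degree three. For an edge $e$ of a shape, let $k_e$ be the sum of the $k_i$ on one side of $e$, and $\lambda_e$ the sum of the $\lambda_{ij}$ over pairs separated by $e$. Weights between $I$ and $J$ are zero.

\begin{propn}\label{tree}
Let $N\leq5$. Suppose Assumption \ref{as1} holds and either $\lambda=0$ or Assumption \ref{as2} holds. Then
\[\tilde T_I(1)\to\sum_{\text{shapes}}\ \prod_e\frac1{1+\lambda_e+\psi_1(k_e)}.\]
Also, $\tilde D_{I,J}(1)$ converges to the corresponding sum over those shapes in which an edge separates $I$ from $J$.
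\end{propn}

By the continuity theorem, this identifies the weak limits of the associated measures on rescaled positions and resistances. Each permitted shape has mass one, its edges have independent exponential lengths of mean one, and positions are obtained by running $X$ along the edges.

\begin{proof}
After normalisation, the errors in Lemma \ref{odes} are $O_\delta(g)$ for $t\in[\delta,1]$, and so tend to zero. Moreover, by (\ref{ratios}), the normalised $\|\cdot\|_1$ norms at time $t$ are eventually at most $Ct^{(2N-3)\alpha}$.

We first show that $D$ can be replaced by $B$. Let $e_N(t)$ be the supremum of the normalised $\|D_{I,J}-B_{I,J}\|_1$ over weights and over pairs of families with $N$ points in all, so that $N\geq4$. The function $D-B$ is non-negative, and the source terms cancel when (\ref{Beq}) is subtracted from (\ref{Deq}). In $\mathcal{L}$ there are $N$ terms with $|L^c|=1$, and the others involve $D-B$ for fewer points. By induction on $N$,
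\[e_N(t)\leq C\delta^{(2N-3)\alpha}+(N\alpha+o(1))\int_\delta^te_N(s)\frac{ds}s+o(1),\qquad t\in[\delta,1].\]
Gronwall's lemma gives $\limsup_n\sup_{[\delta,1]}e_N\leq C\delta^{(N-3)\alpha}$. Hence $e_N\to0$ locally uniformly on $(0,1]$.

By (\ref{Teq}) and (\ref{Beq}), $\tilde T$ and $\tilde B$ are locally equicontinuous in $t$. Any subsequential limits solve the transforms of these equations with no error term, in which $\Phi$ becomes
\[c_t(k):=\alpha t^{-\alpha-1}\int_{\mathbb{B}}\cos(tk\cdot x)\,dx.\]
For $N=2$ the limit $\tilde G_t(k,\lambda)$ thus solves $\partial_t\tilde G=c_t(k)\tilde G^2$. We have $1-\cos y\leq y^2$ and $|1-e^{-y}-y|\leq y^{4/3}$ for $y\geq0$. Together with (\ref{ratios}) and the two assumptions, these give
\[\tilde G_t=t^\alpha\big(1-\lambda t^\alpha+O(t^2+t^{4\alpha/3})\big),\qquad t\downarrow0.\]
Since $\alpha<2$, it follows that $1/\tilde G_t-t^{-\alpha}\to\lambda$. Therefore $\tilde G_t(k,\lambda)=(t^{-\alpha}+\lambda+\psi_t(k))^{-1}$.

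For $N\geq3$, consider the sum over shapes of $\prod_e\tilde G_t(k_e,\lambda_e)$. Differentiating the factor of an edge cuts the shape at that edge and inserts $c_t(k_e)$. So these sums solve the limiting form of (\ref{Teq}). The restricted sums solve that of (\ref{Beq}), with the source term coming from the edge that separates $I$ from $J$. By induction on $N$, the difference between a subsequential limit and the corresponding sum solves the linear equation
\[\partial_tf=f\sum_ic_t(k_i)\tilde G_t\Big(k_i,\sum_j\lambda_{ij}\Big).\]
It is therefore a constant multiple of $\prod_i\tilde G_t(k_i,\sum_j\lambda_{ij})\sim t^{N\alpha}$. When $N\geq4$ it is also $O(t^{(2N-3)\alpha})$, so it vanishes. When $N=3$, it suffices to check that the limit of $\tilde T_I(t)$ is $t^{3\alpha}(1+o(1))$ as $t\downarrow0$. The total mass is $t^{3\alpha}$ by (\ref{ratios}). By Cauchy--Schwarz, the proportion of it on which a given pair has distance above $t^{1/2}r$, or $\ell$ above $t^{\alpha/2}\rho$, is at most $\sqrt{\kappa_3}$ times the square root of the $\hP_{tr}$-probability of this event. That probability is small by Markov's inequality. (The condition on $\ell$ is only needed if $\lambda\neq0$.)
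\end{proof}

We can now evaluate the correction terms in (\ref{exact}). Set
\[w_j:=\int_0^\infty\Pp(X_s\in\mathbb{B})\,e^{-s}\frac{s^j}{j!}\,ds>0.\]
This is the probability that the two ends of a path of $j+1$ edges in the limit tree are within distance one.

\begin{propn}\label{flow}
Under Assumption \ref{as1}, $\dot V/V=-(6w_3+o(1))g$. If Assumption \ref{as2} also holds, then $\dot\rho/\rho-\dot\chi/\chi=-(\frac52w_3+o(1))g$.
\end{propn}
\begin{proof}
We have $a_rS^2/(\varphi\chi)\sim g$. The terms involving $\Delta^\Phi$ are integrals of $a_r\one_{\{0<\|z\|\leq r\}}$ against the measures given by $D_{I,J}$, where $I$ contains $0$ and $J$ consists of $z$ and one other point. The limit measures do not charge the discontinuities of this indicator. The unbounded factors $\ell/\rho$ and $\vartheta/\rho$ are uniformly integrable, since $\hE[\ell^{7/6}(\sum_z\Delta^z(K)+|K|^2)]\lesssim\rho^{7/6}S^2$ by H\"older's inequality and Lemma \ref{delta}. So Proposition \ref{tree} applies to each term.

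If $|I|=2$, there is one permitted shape, in which the path from $0$ to $z$ has three edges. If $|I|=3$, there are three shapes, in which this path has three, four and four edges. Hence
\[\dot\chi/\chi=1-(w_2+o(1))g,\qquad\dot m_2/m_2=3-3(w_2+2w_3+o(1))g,\]
which gives the first claim.

For the term $\hE[\ell\Delta^\Phi]$ we have $I=\{0,x\}$, and the path from $0$ to $x$ has two edges. One is off the path from $0$ to $z$ and contributes $w_2$. The other is on it, and size-biasing its length gives $w_3$.

It remains to evaluate $\Theta$, using the four-point measure. As $\rho\to\infty$, we may use (\ref{rankone}) for all pairs $\{y,z\}$. Its right-hand side is a continuous function of the four-point metric, homogeneous of degree one. It vanishes on the shape in which the path from $0$ to $x$ is disjoint from the path from $y$ to $z$. On each of the other two shapes it equals $s_2^2/s$, where $s_1,s_2,s_3$ are the successive edge lengths from $y$ to $z$ and $s$ is their sum. Since
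\[\int_{s_1+s_2\leq s}\frac{s_2^2}{s}\,ds_1ds_2=\frac12\cdot\frac{s^3}{3!},\]
each of these shapes contributes $w_3/2$. Recalling the factor $\frac12$ in $\Theta$, we obtain
\[\dot W/W=2-\big(2w_2+2w_3+\tfrac12w_3+o(1)\big)g.\]
The second claim follows because $\rho/\chi=W/\chi^2$.
\end{proof}

\section{The critical trajectory}\label{sec5}

To start the flow at weak coupling we use the following result. The moment asymptotics are proved in \cite{H1} under the `hydrodynamic condition'. That condition is verified, and $A_r$ is identified, in \cite{H3}.

\begin{thm}[\cite{H1,H3}]\label{hut}
If $\alpha=d/3<2$ and $\beta=\beta_c$, then for every integer $k\geq1$,
\[\E_r|K|^k\sim(2k-3)!!\,A_r^{k-1}\frac{\alpha}{\beta_c}r^{(2k-1)\alpha}\]
as $r\to\infty$, where $A_r$ is asymptotic to a constant multiple of $(\log r)^{-1/2}$.
\end{thm}

We only need the consequence that $u\to1$, $g\to0$ and $\kappa_4\to15$ at these parameters.

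\begin{propn}\label{trap}
For each sufficiently small $\gamma>0$ there exist $\eps(\gamma)>0$ and $r(\gamma)<\infty$ such that the following holds. If $0\leq\eps\leq\eps(\gamma)$ and $\beta=\beta_c(\alpha)$, then (\ref{region}) and all the conclusions of Lemma \ref{apriori} hold for every $r\geq r(\gamma)$.
\end{propn}
\begin{proof}
Let $\beta_0:=\beta_c(d/3)$. Choose $r_1\geq1/\gamma$ such that $|u-1|<\sqrt\gamma/2$, $g<\gamma/2$ and $\kappa_4<30$ at $(d/3,\beta_0)$ for all $r\geq r_1$. Choose $\Lambda$ in Lemma \ref{apriori} to be valid for all nearby parameters, and put $r_2:=\Lambda r_1/\gamma$. By continuity, there is a rectangle $[d/3,\alpha_+]\times[\beta_-,\beta_+]$, with $\beta_-<\beta_0<\beta_+$, on which $\eps\leq\gamma^2$ and the inequalities (\ref{region}) are strict throughout $[r_1,r_2]$. For parameters in this rectangle, the \emph{exit scale} is the first $r\geq r_1$ at which equality holds in one of them.

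By Lemma \ref{apriori}, $\kappa_4<36$ at the exit scale. We claim that $g<\gamma$ there too, if $\gamma$ is small enough. Otherwise there are $\gamma_n\to0$, and parameters with exit scales $r_n$ at which $g=\gamma_n$. Any choice of scales in $[r_n/2,r_n]$ then satisfies Assumption \ref{as1}, and $g\sim\gamma_n$ on this interval by (\ref{rates}). Proposition \ref{flow} gives
\begin{equation}\label{gflow}
\frac{d\log g}{d\log r}=\eps-(12\alpha w_3+o(1))g
\end{equation}
uniformly there. This is negative, since $\eps\leq\gamma_n^2$. Thus $g>\gamma_n$ at $r_n/2$, a contradiction.

So an exit can only occur at $u=1\pm\sqrt\gamma$, and we call it high or low accordingly. By (\ref{rates}), $d\log u/d\log r=\alpha(u-1)+O(\gamma)$. Exits are therefore transversal, and exiting high and exiting low are disjoint open conditions on $(\alpha,\beta)$.

By Lemma \ref{ghost}, the non-critical parameters $(d/3,\beta_\pm)$ both exit. As $u$ is increasing in $\beta$, comparison with $\beta_0$ shows that $\beta_+$ exits high and $\beta_-$ exits low. The same is then true for all $\alpha$ close to $d/3$. Since $[\beta_-,\beta_+]$ is connected, for each such $\alpha$ it contains a value that never exits. By Lemma \ref{ghost} again, this value is $\beta_c(\alpha)$.
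\end{proof}

From now on $\beta=\beta_c(\alpha)$, $\gamma$ is a small constant, $0\leq\eps\leq\eps(\gamma)$, and all scales are at least $r_0:=r(\gamma)$. In particular, $\chi_r\asymp r^\alpha$.

\section{Resistance estimates}\label{sec6}

To use the second part of Proposition \ref{flow}, we have to verify Assumption \ref{as2}. This needs an argument because $\ell\one_{\{0\lra x\}}$ is not monotone, so the BK inequality does not control its moments. We write $\theta:=1/100$.

\begin{lem}\label{moment}
For all sufficiently large $r$, we have $\hE\ell^{4/3}\leq C\rho^{4/3}$ and $\dot\rho/\rho=1+O(\gamma)$. The constants do not depend on $\eps$.
\end{lem}
\begin{proof}
We begin with a rough lower bound on $\rho$. Let $h(\lambda):=\hE[1-e^{-\lambda\ell}]$. By (\ref{Teq}) for two points and (\ref{rates}),
\[\dot h\geq h(1-h)-C\gamma.\]
Fix $n$ with $\log n/(2+\log n)>1-\theta$, and suppose $\gamma$ is small in terms of $n$. If $h(\lambda)\geq1/2$ at some scale, then $h(\lambda/n)\geq1/(2n)$ there, by concavity. The differential inequality then gives $h(\lambda/n)\geq1/2$ after a further $\tau$-time $2+\log n$, and at all later times. We can start from $\lambda=1$, since $\ell\geq1$. As $h(\lambda)\leq\lambda\rho$, iteration shows that $\rho e^{-(1-\theta)\tau}\to\infty$.

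Next, define
\[\bar\rho_r:=\sup_{r_0\leq s\leq r}\rho_se^{(1-\theta)(\tau_r-\tau_s)},\qquad q_r(b):=\hE_r\big[(1\wedge\ell/b)^2\big],\qquad\mathcal{K}(r):=\sup_{v>0}v^{3/2}q_r(v\bar\rho_r).\]
The function $\mathcal{K}$ is locally bounded, because $\hE\ell^2$ is. Given $v\geq1$, put $n:=v^{1/10}$. If there is an $s\geq r_0$ with $e^{\tau_r-\tau_s}=n$, then $v\bar\rho_r\geq vn^{1-\theta}\bar\rho_s$, and Lemma \ref{trunc} gives
\begin{align*}
v^{3/2}q_r(v\bar\rho_r)&\lesssim v^{3/2}n^{3+2\theta}(vn^{1-\theta})^{-2}+v^{3/2}n^{1+2\theta}\big(\mathcal{K}(s)(vn^{1-\theta})^{-3/2}\big)^{1-\theta}\\
&\lesssim v^{-1/40}(1+\mathcal{K}(s)).
\end{align*}
Otherwise $e^{\tau_r-\tau_{r_0}}<n$, and the second bound in Lemma \ref{trunc} shows that the same quantity is at most $Cv^{-1/3}\hE_{r_0}\ell^2$.

Choose a constant $v_0$ such that the displayed bound is at most $(1+\mathcal{K}(s))/2$ for $v\geq v_0$. Values $v\leq v_0$ contribute at most $v_0^{3/2}$ to $\mathcal{K}(r)$. It follows first that $\mathcal{K}$ is bounded. Now let $r\to\infty$. Large values of $v$ contribute arbitrarily little, while $s\to\infty$ uniformly over bounded $v$. Hence $\limsup\mathcal{K}\leq\max\{v_0^{3/2},(1+\limsup\mathcal{K})/2\}$. So eventually $\hP(\ell\geq v\bar\rho)\leq Cv^{-3/2}$ for all $v$, and $\hE\ell^{4/3}\leq C\bar\rho^{4/3}$.

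By the first paragraph, $\rho=\bar\rho$ at arbitrarily large scales. By (\ref{rhorate}), at large scales $\dot\rho/\rho\geq1-C\gamma>1-\theta$ whenever $\bar\rho\leq2\rho$. Hence $\rho=\bar\rho$ at all sufficiently large scales, which proves both claims.
\end{proof}

\begin{thm}\label{expo}
For small $\eps>0$, we have $S_r\asymp r^{(d+\alpha)/2}$, with constants depending on $\eps$. The limit inferior and limit superior of $\log\rho_r/\log r$ are both $\alpha-\frac5{24}\eps+o(\eps)$ as $\eps\downarrow0$. For $\eps=0$,
\[S_r=r^{2\alpha}(\log r)^{-1/2+o(1)},\qquad\rho_r=r^\alpha(\log r)^{-5/24+o(1)}.\]
\end{thm}
\begin{proof}
By Proposition \ref{trap} and Lemma \ref{moment}, Assumptions \ref{as1} and \ref{as2} hold whenever $\eps_n\to0$ and $r_n$ grows sufficiently quickly. Hence Proposition \ref{flow} gives (\ref{gflow}) and
\begin{equation}\label{rflow}
\frac{d\log(\rho/\chi)}{d\log r}=-\big(\tfrac52\alpha w_3+o(1)\big)g,
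\end{equation}
where $o(1)$ tends to zero as $r\to\infty$ and then $\eps\to0$. For $\eps>0$, comparing (\ref{gflow}) with the logistic equation shows that $\alpha w_3g=(1+o(1))\eps/12$. For $\eps=0$ the error tends to zero as $r\to\infty$, and (\ref{gflow}) gives $\alpha w_3g\sim1/(12\log r)$. In both cases the result follows by integrating (\ref{rflow}) and using $S^2\asymp gr^{d+\alpha}$.
\end{proof}

We also need to know that the resistance is rarely much smaller than its mean. For $s\leq r\leq\infty$, put $\Gamma_{s,r}:=\Psi_s+\Psi_s*G_r*\Psi_s$. We have $\|\Psi_s\|_1\lesssim1/\chi_s$ and $\sup\Psi_s\lesssim s^{-d-\alpha}$. By (\ref{upper}), $\sup(G_\infty-G_s)\leq\int_s^\infty a_t\chi_t^2\,dt\lesssim s^{\alpha-d}$. Consequently,
\begin{equation}\label{Gamma}
\sup\Gamma_{s,r}\lesssim s^{-d-\alpha}\lesssim S_s^{-2},\qquad\|\Gamma_{s,r}\|_1\lesssim\chi_r/\chi_s^2.
\end{equation}
We will use the elementary fact that, in any finite network,
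\begin{equation}\label{parallel}
R(0,Z)^{-1}\leq\sum_{z\in Z}R(0,z)^{-1},
\end{equation}
which follows by taking the minimum of the equilibrium potentials. We write $\ell_s$ and $R_s$ for these quantities in $\omega_s$, and $\Xi(A):=1+|A|/S_s$.

\begin{lem}\label{lowtail}
For each small $\eps\geq0$ there are $c_1,C_1,r_*\in(0,\infty)$ such that $\hP_r(\ell\leq v\rho_r)\leq C_1v^{c_1}$ for all $v>0$ and $r\geq r_*$.
\end{lem}
\begin{proof}
Let $s<r$ and $n:=\chi_r/\chi_s$. We first prove that, for $b\geq1$,
\begin{equation}\label{rec}
\hP_r(\ell\leq b)\leq Cn^{-1}+C\,\hP_s(\ell\leq nb)^{3/2}.
\end{equation}
Let $A$ and $A'$ be the clusters of $0$ and $x$ in $\omega_s$. The case $A=A'$ contributes at most $1/n$, so we condition on $A$ and $A'$ and suppose that they differ.

A \emph{long edge} is a pair with an end in $A\cup A'$ and an arrival in $(s,r]$. An \emph{outer cluster} is a cluster of $\omega_r$ with $A\cup A'$ deleted. A \emph{connector} is either a long edge with both ends in $A\cup A'$, or an outer cluster that receives at least two long edges. Let $Z\subseteq A\cup A'$ be the set of vertices to which connectors are attached. If $0\lra x$ in $\omega_r$, then some connector joins $A$ to $A'$; we call this a link. Current can only leave $A$ or $A'$ through $Z$. So, by (\ref{parallel}), if $\ell_r(0,x)\leq b$ and $|Z|\leq n$, there are $z\in Z\cap A$ and $z'\in Z\cap A'$ with $\ell_s(0,z)\leq nb$ and $\ell_s(x,z')\leq nb$. We call vertices satisfying these inequalities \emph{near}.

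Write $\Gamma(U,U'):=\sum_{y\in U,y'\in U'}\Gamma_{s,r}(y-y')$. A connector is attached at both of two given vertices with conditional probability at most $\Gamma_{s,r}$. So one is attached at a given vertex with probability at most $\pi:=C(|A|+|A'|)/S_s^2$. Distinct connectors occur disjointly. According to whether the connectors at $z$ and $z'$ coincide, one of them is a link, or neither is, the BK inequality gives
\[\Pp(z,z'\in Z,\text{ a link exists}\mid A,A')\leq\Gamma(z,z')+\pi\Gamma(z,A')+\pi\Gamma(A,z')+\pi^2\Gamma(A,A').\]
Sum over near $z$ and $z'$, and over $x$, and take expectations. Each resulting term is a product of a value of $\Gamma_{s,r}$, an increasing function of $A$, and an increasing function of $A'$. By (\ref{markov}) and translation invariance, the total is at most
\[C\|\Gamma_{s,r}\|_1\Big(\chi_s\hE_s\big[\one_{\{\ell\leq nb\}}\Xi(K)^3\big]\Big)^2\lesssim\chi_r\,\hP_s(\ell\leq nb)^{3/2},\]
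where we used (\ref{Gamma}) and H\"older's inequality. When a link exists, $|Z|\leq2|Z\cap A||Z\cap A'|$. The same calculation without the restriction to near vertices therefore shows that the event $|Z|>n$ contributes at most $C/n$ to $\hP_r$. This proves (\ref{rec}).

Fix a constant $y_0>0$, small in terms of the constant in (\ref{rec}). By Proposition \ref{tree} for two points, if $\eps$ is small then we can choose $r_*$ such that
\[f(v):=\sup_{r\geq r_*}\hP_r(\ell\leq v\rho_r)\]
satisfies $f(y_0/2)\leq y_0$. We may also assume that $\rho_r/\rho_s\leq(\chi_r/\chi_s)^2$ for $r\geq s\geq r_*$. Apply (\ref{rec}) with $n=v^{-1/12}$. If $\chi_r<n\chi_{r_*}$, then $v\rho_r<1$ for small $v$, and the probability is zero. Thus, for all small $v$,
\[f(v)\leq Cv^{1/12}+Cf(v^{3/4})^{3/2}.\]
If $v_0$ is small enough, induction gives $f(v_0^{(4/3)^j})\leq y_0^{(4/3)^j}$ for all $j\geq0$. The lemma follows, as $f$ is increasing.
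\end{proof}

\section{Random walk on the incipient infinite cluster}\label{sec7}

Let $p_t(0,0)$ be the probability that the discrete time simple random walk started at the root is there at time $t$. For large $r$, the product $\rho_rS_r$ is continuous and increasing, so for large $t$ we can define $r(t)$ by $\rho_{r(t)}S_{r(t)}=t$. In this section constants may depend on $\eps$.

\begin{thm}\label{heat}
Let $1\leq d\leq5$, and let $\eps=3\alpha-d\geq0$ be sufficiently small. The laws of the rooted graph $K$ under $\Pp_\infty(\,\cdot\mid|K|\geq n)$ at $\beta_c$ are tight in the local topology. There are $c,C>0$ such that every subsequential limit $\mathbb{P}$ satisfies
\[\mathbb{P}\left(v^{-1}\leq S_{r(t)}\,p_{2t}(0,0)\leq v\right)\geq1-Cv^{-c}\]
for all $v\geq1$ and all integers $t\geq C$.
\end{thm}

\begin{thm}\label{spec}
For small $\eps>0$ there are constants $d_s^-(\eps)$ and $d_s^+(\eps)$ such that, for every such $\mathbb{P}$, almost surely,
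\[\liminf_{t\to\infty}\frac{-2\log p_{2t}(0,0)}{\log t}=d_s^-(\eps),\qquad\limsup_{t\to\infty}\frac{-2\log p_{2t}(0,0)}{\log t}=d_s^+(\eps).\]
They satisfy $d_s^\pm(\eps)=\frac43-\frac\eps{18d}+o(\eps)$ as $\eps\downarrow0$. For $\eps=0$, (\ref{mainlog}) holds in $\mathbb{P}$-probability.
\end{thm}

We pass from volume conditioning to the set $\cG$ by taking $h=1/n$ and $M:=M_h$. Lemma \ref{ghost}, at the scale where $S=2n$, gives
\begin{equation}\label{compare}
\Pp_\infty(E\mid|K|\geq n)\leq CM^{-1}\Pp_\infty(E,\,0\lra\cG)
\end{equation}
for any event $E$ depending on the graph. Since $\chi_\infty=\infty$, we have $h/M\to0$ as $n\to\infty$. Lemma \ref{ghost} and (\ref{rates}) also give
\begin{equation}\label{cutvol}
\E_\infty[|K|\wedge b]\lesssim bM_{1/b}\lesssim\chi_s(b/S_s)^{1/3},\qquad1\leq b\leq S_s.
\end{equation}

We study the walk through its resolvent $\mathfrak{g}(T):=\sum_{j\geq0}(1+1/T)^{-j-1}p_j(0,0)$. This is continuous in the local topology, and equals $\deg(0)/\mathrm{Cap}(T)$, where
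\[\mathrm{Cap}(T):=\inf\Big\{\mathcal{E}(f)+T^{-1}\sum_x\deg(x)f(x)^2:f(0)=1\Big\},\qquad\mathcal{E}(f):=\sum_{\{x,y\}\text{ open}}(f(x)-f(y))^2.\]

\begin{lem}\label{green}
For all large $s$ and all $v\geq1$,
\[\limsup_{n\to\infty}\Pp_\infty\big(\mathfrak{g}(\rho_sS_s)\notin[\rho_s/v,v\rho_s]\ \big|\ |K|\geq n\big)\leq Cv^{-c}.\]
\end{lem}
\begin{proof}
We omit the subscript $s$, put $T:=\rho S$, and let $A$ be the cluster of $0$ in $\omega_s$. A long edge is now a pair with an end in $A$ and an arrival after $s$, and outer clusters are those of $\omega_\infty$ with $A$ deleted. The event that $A$ meets $\cG$ has probability at most $h\chi=o(M)$. By (\ref{compare}), it therefore suffices to bound probabilities on $\mathcal{H}:=\{0\lra\cG,\ A\cap\cG=\emptyset\}$ by $CMv^{-c}$. On $\mathcal{H}$ some long edge leads to an outer cluster meeting $\cG$. Given $A$, this has probability at most $C|A|M/\chi$. Hence $\Pp(E\cap\mathcal{H})\lesssim M\hP_s(E)$ for events $E$ determined by $A$.

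We start with the upper bound on $\mathfrak{g}$. By (\ref{cutvol}), $\hP_s(|A|<S/v)\lesssim v^{-1/3}$. The average of $\ell_s(0,x)$ over $x\in A$ has mean $\rho$ under $\hP_s$. So, off an event of $\hP_s$-probability $Cv^{-1/3}$, at least $S/(2v)$ vertices are within resistance $2v\rho$ of the origin. If $f(0)=1$ and $\mathcal{E}(f)\leq1/(8v\rho)$, then $f\geq1/2$ at all these vertices. Therefore $\mathrm{Cap}(T)\geq1/(8v\rho)$. By Lemma \ref{explore}, $\deg(0)\leq v$ outside an event of probability $CM/v$ on $\mathcal{H}$. Thus $\mathfrak{g}(T)\leq8v^2\rho$ with the required probability.

For the lower bound, write $e(\cdot)$ for the number of edges of a graph. Call a long edge \emph{dangling} if it is the only long edge leading to an outer cluster, and this cluster misses $\cG$ and has at most $S$ edges. Let $Z$ be the set of vertices of $A$ incident to a long edge that is not dangling. If $0\notin Z$, let $f$ be the function on $A$ of least energy with $f(0)=1$ and $f|_Z=0$. Extend it to be constant across each dangling edge and on its outer cluster, and to be zero elsewhere. By (\ref{parallel}),
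\begin{equation}\label{capbound}
\mathrm{Cap}(T)\leq\sum_{z\in Z}\frac1{R_s(0,z)}+\frac{2\mathcal{V}}T,\qquad\mathcal{V}:=e(A)+\sum_{\mathcal{C}}(1+e(\mathcal{C})),
\end{equation}
where the last sum is over the outer clusters of dangling edges.

Suppose $z\in Z$ and $\mathcal{H}$ occurs. One possibility is that a long edge at $z$ leads to an outer cluster meeting $\cG$. Otherwise, a connector or an outer cluster with more than $S$ edges is attached at $z$, and a connection from $A$ to $\cG$ occurs disjointly from it. By the BK inequality, (\ref{Gamma}), (\ref{cutvol}) and Lemma \ref{explore},
\[\Pp(z\in Z,\mathcal{H}\mid A)\lesssim\frac M\chi+\Big(\frac{|A|}{S^2}+\frac1S\Big)\frac{|A|M}\chi\lesssim\frac M\chi\,\Xi(A)^2.\]
In the same way, using the increasing weight $1+e(\mathcal{C})\wedge S$,
\[\E[\mathcal{V};\mathcal{H}\mid A]\lesssim(e(A)+|A|)\frac{|A|M}{\chi}.\]
Averaging over $A$ gives $\E[|Z|;\mathcal{H}]\lesssim M$ and $\E[\mathcal{V};\mathcal{H}]\lesssim MS$. By Cauchy--Schwarz and Lemma \ref{lowtail}, it also gives
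\[\Pp\big(\mathcal{H},\ \ell_s(0,z)\leq\rho/v\text{ for some }z\in Z\big)\lesssim M\hE_s\big[\one_{\{\ell\leq\rho/v\}}\Xi(K)^2\big]\lesssim Mv^{-c}.\]
If $v\leq\rho/2$, then off these exceptional events we have $|Z|\leq v$, $\mathcal{V}\leq vS$ and $R_s(0,z)\geq\rho/(2v)$ for $z\in Z$. So (\ref{capbound}) yields $\mathfrak{g}(T)\geq\rho/(4v^2)$. If $v>\rho/2$, the same bound holds because $\mathfrak{g}(T)\geq1/2$. Changing $v$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{heat}]
Tightness follows from (\ref{compare}) and Lemma \ref{explore}. By continuity of $\mathfrak{g}$, the estimate of Lemma \ref{green} holds under $\mathbb{P}$. Write $\rho$ and $S$ for the values at $r(t)$. By reversibility, $p_{2j}(0,0)$ is decreasing in $j$ and $p_{2j+1}(0,0)\leq p_{2j}(0,0)$. Hence, for $T\geq t$,
\[ct\,p_{2t}(0,0)\leq\mathfrak{g}(t),\qquad\mathfrak{g}(T)\leq C\mathfrak{g}(t)+Tp_{2t}(0,0).\]
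Take $T=v^{10}t$. By (\ref{rates}) and Lemma \ref{moment}, $\rho_{r(T)}\geq v^3\rho$. So, with probability at least $1-Cv^{-c}$, we have $\mathfrak{g}(t)\leq v\rho$ and $\mathfrak{g}(T)\geq v^2\rho$. For large $v$, these imply that $v^{-10}\leq Sp_{2t}(0,0)\leq Cv$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spec}]
Apply Theorem \ref{heat} at $t=2^j$ with $v=j^{2/c}$. By the Borel--Cantelli lemma and monotonicity, almost surely $p_{2t}(0,0)=S_{r(t)}^{-1}(\log t)^{O(1)}$. Hence $d_s^\pm$ are the extreme limit points of $2\log S_r/\log(\rho_rS_r)$. Substituting $\alpha=(d+\eps)/3$ in Theorem \ref{expo}, the exponent of $S_r$ is $2d/3+\eps/6$, and those of $\rho_r$ are $d/3+\eps/8+o(\eps)$. Therefore
\[d_s^\pm=\frac{4d/3+\eps/3}{d+7\eps/24+o(\eps)}=\frac43-\frac\eps{18d}+o(\eps).\]
When $\eps=0$, we have $t=r(t)^{3\alpha}(\log t)^{-17/24+o(1)}$. So $S_{r(t)}=t^{2/3}(\log t)^{17/36-1/2+o(1)}$, and (\ref{mainlog}) follows from Theorem \ref{heat}.
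\end{proof}

\appendix
\section{Appendix}

The two results below are proved in the setting fixed at the end of Section \ref{sec5}.

\subsection{Truncated second moment of the resistance}

Recall that $q_r(b)=\hE_r[(1\wedge\ell/b)^2]$ and $\theta=1/100$.

\begin{lem}\label{trunc}
If $r_0\leq s\leq r$, $b>0$ and $n:=e^{\tau_r-\tau_s}$, then
\[q_r(b)\lesssim n^{3+2\theta}(\rho_s/b)^2+n^{1+2\theta}q_s(b)^{1-\theta},\qquad q_r(b)\leq n^{3+\theta}q_s(b).\]
\end{lem}
\begin{proof}
The function $f(\ell):=1\wedge\ell/b$ is subadditive. Put
\[H(z):=\sum_{x\in K(z)}f(\ell(z,x)),\qquad U:=\chi q,\qquad Y(z):=\E[H(0)H(z);0\not\lra z].\]
Edges inside a cluster can only decrease $f$, and an edge joining $K(0)$ to $K(z)$ can only decrease $Y(z)$. When $K(0)$ gains a cluster through an edge $\{y,y'\}$, the increase in $H(0)$ is at most $f(\ell(0,y))|K(y')|+H(y')$. In the resulting terms, condition on the clusters that carry a factor $f$, and bound the remaining increasing factor as in (\ref{markov}). Treating $U$ in the same way gives
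\begin{equation}\label{UY}
U'\leq2\varphi\chi U+2\sum_z\Phi(z)Y(z),\qquad Y'\leq2\varphi\chi Y+2G*\Phi*Y.
\end{equation}
Write $f_i:=f(\ell_i)$ for values on the two clusters. From $2f_1f_2\leq f_1^2+f_2^2$ we get $Y\leq\chi U$, and so $\dot U\leq4U$. As $\chi_r\geq n^{1-\theta}\chi_s$ by (\ref{rates}), this proves the second claim.

For the first, we bound $Y$ at scale $s$ using
\[f_1f_2\leq\frac{n\rho_s}b(f_1+f_2)+f_1^2\one_{\{\ell_2>n\rho_s\}}+f_2^2\one_{\{\ell_1>n\rho_s\}}.\]
Let $\Delta^z_*$ be the sum over $x$ of $\Delta_F$ for the connection function $F=\one\{z\lra x,\ \ell(z,x)\leq n\rho_s\}$. Given $K(0)$, the expected number of points $x$ in a different cluster $K(z)$ with $\ell(z,x)>n\rho_s$ is at most
\[\chi_s\hP_s(\ell>n\rho_s)+\Delta_*^z(K(0))\leq\chi_s/n+\Delta_*^z(K(0)).\]
It follows that $Y_s\leq Y^0+Y^1$, where $Y^0$ is the constant $2\chi_s^2(n(\rho_s/b)^2+q_s/n)$, and $Y^1\geq0$ satisfies
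\[\|Y^1\|_1\leq2\chi_s\hE_s\Big[f^2\sum_z\Delta^z_*(K)\Big]\lesssim\chi_sS_s^2q_s^{1-\theta}\lesssim\chi_s^2s^dq_s^{1-\theta}.\]
Here we used H\"older's inequality, Lemma \ref{delta} with $p=1/\theta$, and $g\leq1$.

Since $G*\Phi$ has total mass $\varphi\chi$, the second inequality of (\ref{UY}) gives $Y_t\leq e^{4(\tau_t-\tau_s)}(Y^0+\nu_t*Y^1)$ for $t\geq s$, where $\nu_t$ is a probability measure on $\Zd$. Inserting this into the first inequality,
\[U_r\leq n^2U_s+2n^2\int_s^re^{2(\tau_t-\tau_s)}\big(\varphi_tY^0+a_t\|Y^1\|_1\big)\,dt.\]
By (\ref{rates}), the integral of $e^{2(\tau_t-\tau_s)}\varphi_t$ is at most $Cn^{1+\theta}/\chi_s$. Since $2\alpha+C\sqrt\gamma<d+\alpha$, the integral of $e^{2(\tau_t-\tau_s)}a_t$ is at most $Cs^{-d-\alpha}\lesssim1/(\chi_ss^d)$. Dividing by $\chi_r$ completes the proof.
\end{proof}

\subsection{Edge counts and intrinsic balls}

\begin{lem}\label{explore}
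For $b\geq1$ we have $\E_\infty[e(K)\wedge b]\lesssim\E_\infty[|K|\wedge b]$, and $\E_s[e(K)^2]\lesssim m_2(s)$. If $\mathcal{B}_j$ is the ball of radius $j$ about $0$ in the graph metric of $\omega_\infty$, then $\E_\infty[|\mathcal{B}_j|;0\lra\cG]\leq C_jM_h$.
\end{lem}
\begin{proof}
Explore $K$ one vertex at a time. The numbers of new edges found are dominated by independent Poisson variables of bounded mean, and $|K|$ is a stopping time. Moreover, $e(K)\wedge b$ is at most $|K|\wedge b$ plus the number of edges found in the first $|K|\wedge\lceil b\rceil$ steps. The first two claims follow from Wald's identities. For the last, reveal all pairs with an end in $\mathcal{B}_{j-1}$. If $0\lra\cG$, then some vertex of $\mathcal{B}_j$ is connected to $\cG$ without using these pairs. This has conditional probability at most $|\mathcal{B}_j|M_h$. Finally, $\E_\infty|\mathcal{B}_j|^2<\infty$ by comparison with a Poisson branching process.
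\end{proof}

\end{document}
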